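\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb{R}}
\def\Dt{\partial_t}
\def\Dx{\partial_x}
\def\eb{\varepsilon}
\def\Cal{\mathcal}
\def\supp{\operatorname{supp}}
\def\sgn{\operatorname{sgn}}
\def\Ree{\operatorname{Re}}
\def\clin{c_{\rm lin}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[The speed of spinodal decomposition]
{The speed of spinodal decomposition in the Cahn-Hilliard equation
with singular potentials and dynamic boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the speed at which phase separation, started by a wall or
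by a localized disturbance, invades an unstable homogeneous mixture. We
consider planar solutions of the Cahn-Hilliard equation with the
logarithmic potential, at any subcritical temperature, or with the
quartic potential. For critical and nearly critical compositions, we
prove that every nontrivial solution spreads exactly at the speed
predicted by the marginal stability conjecture. For all spinodal
compositions, we prove that no smaller speed occurs. The data may be
large, and neither a sign condition at the wall nor separation from the
pure states is needed. The same method gives the speed conjectured by
Dee and Langer for the Swift-Hohenberg equation.
\end{abstract}

\maketitle

\section{Introduction}

The Cahn-Hilliard system \cite{CH}
\begin{equation}\label{0.ch}
\begin{cases}
\Dt u=\Delta\mu,\\
\mu=-\Delta u+\tilde f(u),\ \ \tilde f(u)=f(u)-\lambda u,
\end{cases}
\end{equation}
governs the composition $u$ and the chemical potential $\mu$ of a binary
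mixture after a quench. The entropy of mixing gives the singular
nonlinearity
\begin{equation}\label{0.log}
f(u)=\ln\frac{1+u}{1-u},\ \ u\in(-1,1),
\end{equation}
for which the subcritical temperatures correspond to $\lambda>2$. The
usual regular substitute is $f(u)=u^3$ with $\lambda>0$. A homogeneous
mixture $u\equiv m$ is unstable if $\alpha:=-\tilde f'(m)>0$. It then
breaks up into domains of the two phases, a process known as spinodal
decomposition.

In a confined mixture, the walls take part in this process. On an
impermeable wall $\Gamma$, one imposes $\partial_n\mu=0$ together with
the dynamic boundary condition
\begin{equation}\label{0.dyn}
\Dt u-\Delta_\Gamma u+g(u)+\partial_nu=h,
\end{equation}
see \cite{FMD}. For singular potentials, this problem was solved in
\cite{GMS} under a sign condition on $g$. Miranville and Zelik \cite{MZ}
showed that, without this condition, the solution can reach the pure
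states on the wall and \eqref{0.dyn} can fail in the usual sense. They
introduced variational solutions, proved their existence and uniqueness
and constructed finite-dimensional attractors. Well-posedness,
separation from the pure states and convergence to equilibrium have
since been studied for many wall laws, see \cite{FW}, \cite{LW} and the
review \cite{Wu}.

These results do not describe how the influence of a wall reaches the
bulk. A wall which prefers one of the components disturbs the unstable
mixture, and layers of the two phases then form one after another in
front of it. This is surface-directed spinodal decomposition, see
\cite{BE} and \cite{J}. The basic question is how fast the layered
region advances.

The expected answer comes from the marginal stability conjecture of Dee
and Langer \cite{DL}, according to which the speed is that of the
equation linearized at the unstable state. For \eqref{0.ch}, this is
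\begin{equation}\label{0.speed}
\clin=\frac{2(3+\sqrt7)}{(1+\sqrt7)^{3/2}}\,\alpha^{3/2}
\approx1.622\,\alpha^{3/2},
\end{equation}
see \cite{LG} and the survey \cite{vS}. For equations with a comparison
principle, such statements are classical \cite{AW}. Without this
principle, speed selection was proved by Avery and Scheel \cite{AS} and
Avery \cite{Av} for open classes of data close to a rigidly propagating,
marginally stable front. Much less is known for fronts which leave a
pattern behind. Their existence was proved in \cite{CE1} for the
Swift-Hohenberg equation and in \cite{Sch} for the Cahn-Hilliard
equation, local stability results are given in \cite{ES} and
\cite{ACRS}, and an upper bound on the speed for the Swift-Hohenberg
equation is given in \cite{CE2}. We are not aware of a proof that
localized data spread at the linear speed for either of these two
equations.

The purpose of this paper is to give such a proof. We consider a mixture
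filling the half-space $x>0$ and solutions which depend on $t$ and $x$
only, as is the case for a homogeneous mixture next to a homogeneous
wall. We assume that $u(0)-m$ has bounded support and denote by
\begin{equation}\label{0.X}
X_\eb(t):=\sup\{x\ge0:\ |u(\tau,x)-m|>\eb\ \text{ for some }
\tau\in[0,t]\},\ \ \sup\emptyset:=0,
\end{equation}
the depth reached by the decomposition up to time $t$. Our main result,
Theorem \ref{Th.main}, states that
\begin{equation}\label{0.main}
\lim_{t\to\infty}\frac{X_\eb(t)}t=\clin
\end{equation}
for {\it every} solution other than $u\equiv m$ and every
$\eb\le\eb_0$, where $\eb_0>0$ does not depend on the solution. It holds
for the logarithmic potential at every subcritical temperature, for the
power-like singular potentials of \cite{MZ} and for the quartic
potential, provided that $m$ lies in a neighborhood of the critical
composition $m=0$. It applies to variational solutions which touch the
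pure states, and it also holds on the whole line. For an arbitrary
unstable composition, we prove that $\limsup X_\eb(t)/t\ge\clin$.
Finally, we obtain the analogue of \eqref{0.main} for the
Swift-Hohenberg equation, the model considered in \cite{DL}.

The difficulty in the upper bound is the conservation of mass. Mass can
cross an almost pure region arbitrarily fast, so that the nonlinearity
has no sign in exponentially weighted norms, although $f$ is monotone.
We let the weight depend on the excess mass lying ahead of the point
$x$. Under a proper choice of this dependence, the weighted functional
grows at most at the linear rate, for solutions of any amplitude. The
proof is an explicit calibration. (For exponential weights in second
order gradient systems, see, e.g., \cite{LMN}.)

The difficulty in the lower bound is that the solution oscillates, so
that the nonlinearity could cancel the growing modes. We first show that
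the asymptotic amplitudes of the steep modes form a holomorphic function
which, by unique continuation, does not vanish identically. Hence, the
solution is not exponentially small near $x=\clin t$. We then show that
a weighted Dirichlet quotient is almost monotone wherever the solution
is small. Together with the uncertainty principle, this forces the
solution to reach a fixed size. The quotient comes from the logarithmic
convexity method of Agmon and Nirenberg \cite{AN}.

This paper is divided as follows. Section \ref{s1} contains the setting
and the preliminary estimates. The upper and lower bounds on the speed
are derived in Sections \ref{s2} and \ref{s3}, respectively, and the
main results are deduced in Section \ref{s4}. Two lemmas on operators
with constant coefficients are proved in the Appendix.

\section{Setting of the problem and preliminary estimates}\label{s1}

For planar solutions, problem \eqref{0.ch}, \eqref{0.dyn} reads
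\begin{equation}\label{1.main}
\begin{cases}
\Dt u=\Dx^2\mu,\ \ \mu=-\Dx^2u+f(u)-\lambda u,\ \ x>0,\\
\Dx\mu=0,\ \ \Dt u+g(u)-\Dx u=h,\ \ x=0,\\
u\big|_{t=0}=u_0.
\end{cases}
\end{equation}
Here, $h\in\R$ and, as in \cite{MZ}, $g(z)-z$ is bounded in $C^2(\R)$.
For singular potentials, only the values of $g$ on $[-1,1]$ matter, and
these are arbitrary. The nonlinearity $f$ is defined on an interval $I$.
We assume that either $I=\R$ and $f(z)=z^3$, or
\begin{equation}\label{1.f}
I=(-1,1),\ \ f\in C^\infty(I),\ \ f'\ge0,\ \
\lim_{z\to\pm1}f(z)=\pm\infty.
\end{equation}
We fix $m\in I$ such that $\alpha=\lambda-f'(m)>0$ and set
$$
F(z):=\int_m^z(f(s)-f(m))\,ds,\ \ \ W(z):=F(z)-\frac\lambda2(z-m)^2,
$$
with $F=+\infty$ outside $\bar I$. We always assume that
$u_0-m\in H^1(\R^+)$ has bounded support and that
$F(u_0)\in L^1(\R^+)$, and we set $U_0(x):=-\int_x^\infty(u_0-m)\,dy$.
The norm and the inner product of $L^2$ are denoted by $\|\cdot\|$ and
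$(\cdot,\cdot)$. Throughout, $\chi$ is a fixed smooth nondecreasing
function with $\chi(x)=0$ for $x\le1$ and $\chi(x)=1$ for $x\ge2$.

We only use the following properties of the solutions. The dynamic
boundary condition is not among them.

\begin{definition}\label{Def.sol} A function $u=m+\Dx U$ is an {\it
energy solution} if
\par
1) $U\in L^\infty(0,T;H^2(\R^+))$ and $\Dt U\in L^2((0,T)\times\R^+)$
for every $T>0$, $U(0)=U_0$ and $U(t,0)\equiv U_0(0)$.
\par
2) For almost all $t$, $u(t)\in I$ almost everywhere, $\Dx^2u(t)$ and
$f(u(t))$ belong to $L^2_{\rm loc}(0,\infty)$, and $\Dt U=\Dx\mu$ with
$\mu$ as in \eqref{1.main}.
\par
3) There is a constant $C$ such that, for all $t\ge0$,
\begin{equation}\label{1.energy}
\int_0^\infty\Big(\frac12|\Dx u(t)|^2+W(u(t))\Big)dx
+\int_0^t\|\Dx\mu(\tau)\|^2\,d\tau\le C.
\end{equation}
\end{definition}

By interpolation, $u$ is continuous and $u(t,x)\to m$ as $x\to\infty$,
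locally uniformly in $t$.

Problem \eqref{1.main} is the gradient flow in $L^2(\R^+)\times\R$ of
$$
\Cal E(U,\psi):=\int_0^\infty\Big(\frac12|\Dx^2U|^2+W(m+\Dx U)\Big)dx
+\int_0^\psi(g(z)-h)\,dz,
$$
where $\Cal E:=+\infty$ unless $U\in H^2(\R^+)$, $U(0)=U_0(0)$ and
$m+\Dx U(0)=\psi$. The inclusion
$-\Dt(U,\psi)\in\partial\Cal E(U,\psi)$ is the counterpart on the
half-line of the variational inequality of \cite{MZ}, and we call its
solutions variational.

\begin{proposition}\label{Prop.ex} Problem \eqref{1.main} has a unique
variational solution, and this solution is an energy solution.
\end{proposition}
\begin{proof} If $Z(0)=0$, then $\|\Dx Z\|^2\le\|Z\|\,\|\Dx^2Z\|$.
Hence, $\Cal E$ becomes convex and lower semicontinuous after adding a
multiple of the squared norm. The theory of Lipschitz perturbations of
subdifferentials \cite[Chapter III]{Br} gives a unique solution starting
from $(U_0,u_0(0))$, which has a locally square integrable time
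derivative and satisfies the energy identity. The wall energy is bounded
from below, so that 1) and 3) hold.

To verify 2), we fix a time at which the inclusion holds and denote by
$\mu$ a primitive of $\Dt U$. For every $r>0$, the function $u$
minimizes
$\int_0^r(\frac12|\Dx v|^2+F(v)+(f(m)-\mu-\lambda u)v)\,dx$ among the
functions $v$ with the same boundary values and the same integral. Since
$u$ is close to $m$ for large $x$, the integral constraint has, for
large $r$, a Lagrange multiplier independent of $r$, which we include in
$\mu$. We now replace $f$ by its Yosida approximations $f_n$ in the
resulting Dirichlet problem and multiply the equation for the minimizer
$v_n$ by $\theta^2f_n(v_n)$, where $\theta\in C_0^\infty(0,r)$. As
$f_n'\ge0$, this bounds $\theta f_n(v_n)$ in $L^2$. Passing to the limit
by the maximal monotonicity of $f$, we obtain 2).
\end{proof}

We now choose convenient units. Let
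\begin{equation}\label{1.N}
N:=3+\sqrt7,\ \ a:=4N-8,\ \ \text{so that}\ \ N^2=6N-2,\ \ 5.6<N<5.7.
\end{equation}
We take $(\alpha/a)^{1/2}x$ and $(\alpha/a)^2t$ as the new variables $x$
and $t$ and write $u=m+\beta w$, where $\beta>0$ is such that
$[m-\beta,m+\beta]\subset I$. Keeping the letters $U$, $\mu$ and $W$ for
the rescaled quantities, we have
\begin{equation}\label{1.U}
w=\Dx U,\ \ \Dt U=\Dx\mu,\ \ \mu=-\Dx^2w-aw+\varphi(w),
\end{equation}
where
\begin{equation}\label{1.phi}
\varphi(w):=\frac a{\alpha\beta}
\big(f(m+\beta w)-f(m)-f'(m)\beta w\big).
\end{equation}
Thus, $w$ solves
\begin{equation}\label{1.gen}
\Dt w=\omega(\Dx)w+\Cal G[w],\ \ \ \omega(\nu):=-\nu^4-a\nu^2-b,
\end{equation}
with $b=0$ and $\Cal G[w]=\Dx^2\varphi(w)$. For real $\eta$ and $k$,
\begin{equation}\label{1.symb}
\begin{gathered}
\Ree\omega(\eta+ik)=\Lambda(\eta)-(k^2-k_\eta^2)^2,\\
k_\eta^2:=3\eta^2+\frac a2,\ \ \
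\Lambda(\eta):=8\eta^4+2a\eta^2+\frac{a^2}4-b.
\end{gathered}
\end{equation}
The linear spreading speed is $c_*:=\min_{\eta>0}\Lambda(\eta)/\eta$. By
\eqref{1.N}, $\Lambda(1)=\Lambda'(1)=16N$. Since $\Lambda$ is strictly
convex,
\begin{equation}\label{1.c}
c_*=\Lambda(1)=\Lambda'(1),\ \ \ \Lambda(\eta)>c_*\eta\ \text{ for }
\eta\ne1.
\end{equation}
In the original units, the speed $c_*=16N$ becomes
$16N(\alpha/a)^{3/2}=\clin$.

In order to cover the Swift-Hohenberg equation, we also allow, in the
rest of this section, in Section \ref{s3} and in the Appendix, the
nonlinearity $\Cal G[w]=-w^3$ and any $a>0$ and $b\in[0,a^2/4)$ for
which \eqref{1.c} holds. In both cases,
\begin{equation}\label{1.quad}
|\Cal G[w]|\le C\sum_{j\le2}|\Dx^jw|^2\ \ \text{ if }|w|\le1.
\end{equation}

\begin{lemma}\label{Lem.reg} A continuous solution of \eqref{1.gen} is
smooth in any open set where $|w|\le1$. If $|w|\le1$ in
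$\Cal C:=[t-1,t]\times[x-1,x+1]$, then
$$
|\Dx^jw(t,x)|\le C_j\|w\|_{L^2(\Cal C)},\ \ j\ge0,
$$
where the constants $C_j$ only depend on the equation.
\end{lemma}
Indeed, $(\Dt+\Dx^4)w$ is a sum of derivatives of order at most two of
smooth functions of $w$. The interior $L^p$ and Schauder estimates thus
bound all the derivatives of $w$ in smaller cylinders. Writing then
$\varphi(w)=(\varphi(w)/w)w$, we regard \eqref{1.gen} as a linear
homogeneous equation with smooth coefficients and apply the interior
estimates once more.

Wherever $w(0)$ vanishes, we extend $w$ by zero to $t<0$. The extension
is still a solution, so that the lemma applies there down to $t=0$.

\begin{lemma}\label{Lem.dec} Let $w\in L^\infty(0,T;L^2(r,\infty))$ be a
continuous solution of \eqref{1.gen} in $[0,T]\times[r,\infty)$ with
$|w|\le1$ and $w(0)=0$. Then, $e^{\eta x}\Dx^jw$ is bounded in
$[0,T]\times[r+1,\infty)$ for all $\eta>0$ and $j\ge0$.
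\end{lemma}
\begin{proof} The function $v=\chi(x-r)w$ solves
$\Dt v+\Dx^4v=\Dx^2(b_1v)+b_2v+b_3$, $v(0)=0$, where the $b_i$ are
bounded and $b_3$ has compact support. We multiply this equation by
$\rho^2v$, where $\rho=e^{\eta x}/(1+\delta e^{\eta x})$. Since
$|\rho'|+|\rho''|\le C\rho$ uniformly in $\delta>0$, the Gronwall
inequality bounds $\|\rho v(t)\|$ independently of $\delta$. It remains
to let $\delta\to0$ and to use Lemma \ref{Lem.reg}.
\end{proof}

\section{A weighted Lyapunov functional and the upper bound}\label{s2}

In this section, we consider \eqref{1.U} under the assumption that
$\varphi=\varphi_0+\varphi_1$ on its interval of definition, where
$\varphi_0$ and $\varphi_1$ are Borel functions such that
\begin{equation}\label{2.str}
\begin{cases}
1.\ \ 0\le w\varphi_0(w)\le4w^4,\ \ |w|\le1,\\
2.\ \ w\varphi_0(w)\ge4w^4,\ \ |w|>1,\\
3.\ \ |\varphi_1(w)|\le\delta_0w^2.
\end{cases}
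\end{equation}
Here, $\delta_0>0$ is an absolute constant which is fixed in Lemma
\ref{Lem.cal}. We first check that this covers the usual potentials.

\begin{lemma}\label{Lem.pot} Assume, in addition, that $\lambda>f'(0)$,
that $f$ is odd and that
\begin{equation}\label{2.f}
J(z):=\frac{f(z)-f'(0)z}{z^3}\ \text{ is nonnegative and nondecreasing
for $z>0$.}
\end{equation}
Then, there exists $m_0>0$ such that, for $|m|\le m_0$, we have
$\alpha>0$ and \eqref{2.str} holds for a suitable $\beta$.
\end{lemma}
\begin{proof} If $f(z)=z^3$, we take $\beta=2(\alpha/a)^{1/2}$ and find
$\varphi(w)=4w^3+12\beta^{-1}mw^2$. In the singular case, $z^2J(z)$ runs
from $0$ to $\infty$ on $(0,1)$, and we fix $\beta\in(0,1)$ by
$a\beta^2J(\beta)=4(\lambda-f'(0))$. Let $\varphi^m$ be the function
\eqref{1.phi}. Then, $\varphi^0(w)=4w^3J(\beta|w|)/J(\beta)$ satisfies
the first two conditions of \eqref{2.str}. As $f$ blows up at $\pm1$,
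there is $w_1\in(1,1/\beta)$ such that $w\varphi^m(w)\ge4w^4$ for
$|w|\ge w_1$ and all small $m$. On $[-w_1,w_1]$, the difference
$\varphi^m-\varphi^0$ tends to zero in $C^2$ as $m\to0$ and has a double
zero at the origin. We can thus take $\varphi_0=\varphi^0$ on this
segment and $\varphi_0=\varphi^m$ outside it.
\end{proof}

Condition \eqref{2.f} holds whenever $f$ is an odd power series with
nonnegative coefficients. In particular, it holds for \eqref{0.log} and
for $f(z)=z(1-z^2)^{-p}$, $p>0$.

We now introduce the notation
$$
s:=2U,\ \ p:=\Dx w,\ \ \sigma:=\max\{-1,\min\{s,1\}\},\ \
E:=e^{(|s|-1)_+},
$$
and we set $\iota:=\sgn s$ if $|s|>1$ and $\iota:=0$ otherwise. The
density of our functional is
\begin{equation}\label{2.H}
H(U):=\frac{E\sigma^2+E-1}8,\ \ \text{so that}\ \
H'=\frac{E\sigma}2,\ \ H''=E,\ \ H\ge\frac{U^2}2.
\end{equation}
It is quadratic for $|U|\le1/2$ and exponential beyond. Since
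$\Dx s=2w$,
\begin{equation}\label{2.der}
\begin{aligned}
\Dx(e^{2x}H')&=e^{2x}E(w+\sigma),\\
\Dx^2(e^{2x}H')&=e^{2x}E(p+4w+2\sigma+2\iota w^2).
\end{aligned}
\end{equation}
Multiplying $\Dt U=\Dx\mu$ by $e^{2x}H'$ and integrating by parts, we
see that, up to boundary terms,
$(\frac d{dt}-2c_*)\int e^{2x}H\,dx=-\int e^{2x}\Cal L\,dx$, where
\begin{equation}\label{2.L}
\Cal L:=E\big[p^2+(4w+2\sigma+2\iota w^2)p
+(w+\sigma)(\varphi(w)-aw)\big]+32NH.
\end{equation}
The next lemma shows that $e^{2x}\Cal L$ is nonnegative up to a total
derivative. For a function $\Pi$ of $(s,w)$, we write
$$
\Cal N[\Pi]:=e^{-2x}\Dx\big(e^{2x}\Pi(s,w)\big)
=2\Pi+2w\,\partial_s\Pi+p\,\partial_w\Pi.
$$

\begin{lemma}\label{Lem.cal} There exists an absolute constant
$\delta_0>0$ with the following property. If \eqref{2.str} holds, there
is a locally Lipschitz function $\Pi$ such that
$|\Pi|\le CE(\sigma^2+w^2)$ and
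\begin{equation}\label{2.cal}
\Cal L+\Cal N[\Pi]\ge0\ \text{ almost everywhere}
\end{equation}
for every $U\in H^2_{\rm loc}$ for which $\varphi(w)$ is defined almost
everywhere.
\end{lemma}
\begin{proof} Let $\zeta:=p+2w+N\sigma$ and
$\Pi_0:=(2N-2)(E\sigma w+4H)$. We have
$\Cal N[E\sigma w]=E(\sigma p+2\sigma w+2w^2)$ and
$\Cal N[H]=2H+\frac12E\sigma w$. Together with \eqref{1.N}, this gives
\begin{equation}\label{2.L0}
\begin{gathered}
\Cal L+\Cal N[\Pi_0]=\Cal L_0+E(w+\sigma)\varphi_1,\\
\Cal L_0:=E\big[\zeta^2+2\iota w^2p+(w+\sigma)\varphi_0\big]+N^2(E-1).
\end{gathered}
\end{equation}
Let $\kappa(w):=\varphi_0(w)/(2N)$ for $|w|\le1$ and $\kappa(w):=0$
otherwise, and set
\begin{gather*}
\Pi_1:=2\int_0^w\kappa(z)\,dz\ge0,\ \ \ \Pi_2:=2(1-s^2)-(w+s)^2,\\
\Pi_3:=-(w+1)^2+(E-1)\pi(w),\ \ \ \pi(w):=3-N+w-w^2.
\end{gather*}
We define $\Pi_*:=\min\{\Pi_1,\Pi_2\}$ for $|s|\le1$, $\Pi_*:=\Pi_3$ for
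$s>1$ and $\Pi_*(s,w):=\Pi_3(-s,-w)$ for $s<-1$. As $\Pi_2\le0\le\Pi_1$
for $|s|=1$, this function is continuous and locally Lipschitz. Two
absolutely continuous functions of $x$ have the same derivative almost
everywhere on the set where they agree. We can thus compute
$\Cal N[\Pi_*]$ branch by branch. Below, we write $v:=|w|-1$ when
$|w|>1$, and we use the following consequences of \eqref{2.str}:
\begin{equation}\label{2.low}
(w+\sigma)\varphi_0\ge
\begin{cases}
-4|w|^3(1-|w|)\ge-\frac12,& |w|\le1,\\
4w^3(w+\sigma)\ge4|w|^3v,& |w|>1.
\end{cases}
\end{equation}

{\it Case 1: $|s|\le1$ and $\Pi_1\le\Pi_2$.} If $|w|\le1$, then
$s\varphi_0=2\kappa(\zeta-p-2w)$, so that
$$
\Cal L_0+\Cal N[\Pi_1]=\zeta^2+2\kappa\zeta+(2N-4)\kappa w+2\Pi_1
\ge\frac12\zeta^2,
$$
because $\kappa^2\le\kappa w$. If $|w|>1$, the left-hand side equals
$\zeta^2+(w+s)\varphi_0+2\Pi_1$, and the same bound holds.

{\it Case 2: $|s|\le1$ and $\Pi_2<\Pi_1$.} Since $\Dx(w+s)=\zeta-Ns$, we
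have $\Cal L_0+\Cal N[\Pi_2]=(\zeta-w-s)^2+q_1$, where
$$
q_1:=4-3w^2-(14-2N)sw+(2N-7)s^2+(w+s)\varphi_0.
$$
Let first $sw\ge0$. For $|w|\le1$, the last term is nonnegative and
minimizing the others in $s$ gives $q_1\ge4-\frac72w^2\ge\frac12$. For
$|w|>1$, the last term is at least $4w^4+4sw$, so that $q_1\ge4+w^4$.
Let now $sw<0$. Then, $q_1\ge4-3w^2+(w+s)\varphi_0$. By \eqref{2.low},
this is at least $\frac12$ for $|w|\le1$ and at least $1-2v+9v^2+4v^4$
for $|w|>1$.

{\it Case 3: $s>1$.} Here, $\sigma=\iota=1$ and
$\Cal L_0+\Cal N[\Pi_3]=\Cal I_2+(E-1)\Cal I_3$, where
\begin{align*}
\Cal I_2&:=\zeta^2+2(w^2-w-1)p-2(w+1)^2+2w\pi+(w+1)\varphi_0,\\
\Cal I_3&:=\zeta^2+(2w^2-2w+1)p+2(w+1)\pi+N^2+(w+1)\varphi_0.
\end{align*}
Substituting $p=\zeta-2w-N$, we find
$\Cal I_2=(\zeta+w^2-w-1)^2+q_2$ and
$\Cal I_3=(\zeta+w^2-w+\frac12)^2+q_3$, with
\begin{align*}
q_2&:=1+(1-w^2)(w^2+4w+2N-4)+(w+1)\varphi_0,\\
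q_3&:=-w^4-4w^3-(2N-2)w^2+7w+3N+\tfrac{15}4+(w+1)\varphi_0.
\end{align*}
For $|w|\le1$, \eqref{2.low} gives $q_2\ge\frac12$ and, since
$|7w-4w^3|\le7$, also $q_3\ge1$. For $|w|>1$, it gives
\begin{align*}
q_2&\ge3w^4-(2N-5)w^2-4|w|+2N-3\ge1-5v+11v^2+3v^4,\\
q_3&\ge3w^4-10w^2-7|w|+20\ge3(w^2-2)^2+1.
\end{align*}
The case $s<-1$ follows by changing the signs of $s$, $w$ and $p$, which
preserves \eqref{2.str}.

Thus, each $q_i$ is at least $c(1+w^4)$, and each completed square
differs from $\zeta^2$ by a shift of order $1+w^2$. Consequently, there
is an absolute constant $c_0>0$ such that
\begin{equation}\label{2.out}
\Cal L_0+\Cal N[\Pi_*]\ge c_0E(1+w^4+\zeta^2)\ \ \text{outside Case 1.}
\end{equation}

It remains to gain a cubic term in Case 1, where $(s,w)$ lies in the
fixed ellipse $\{\Pi_2\ge0\}$. The positive definite form
$A:=w^2+sw+\frac N2s^2$ satisfies $(2w+s)^2\le4A$ and, for $|s|\le1$,
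$\Dx A=(2w+s)\zeta-2A$. Therefore,
$$
\Cal N[-A^{3/2}]\ge A^{3/2}-3A|\zeta|,\ \ |s|\le1.
$$
Let $\theta\in C_0^\infty(\R^2)$ be equal to one near the ellipse and
set $\Pi_4:=-\delta_1\theta A^{3/2}$, where $\delta_1>0$ is a small
absolute constant. In Case 1,
$$
\Cal L_0+\Cal N[\Pi_*+\Pi_4]\ge\delta_1A^{3/2}-\frac92\delta_1^2A^2
\ge\frac{\delta_1}2A^{3/2}.
$$
In the other cases, $|\Cal N[\Pi_4]|\le C\delta_1(1+|\zeta|)$ is at most
half of the right-hand side of \eqref{2.out}. Hence, for some absolute
$\delta_0>0$,
$$
\Cal L_0+\Cal N[\Pi_*+\Pi_4]\ge\delta_0Ew^2(|w|+|\sigma|)
$$
in all cases. By \eqref{2.L0} and \eqref{2.str}, the function
$\Pi:=\Pi_0+\Pi_*+\Pi_4$ satisfies \eqref{2.cal}. The bound on $|\Pi|$
is clear, since $\Pi_*=\Pi_1$ near the origin.
\end{proof}

We can now state the main result of this section.

\begin{theorem}\label{Th.up} Let \eqref{2.str} hold. Then, every energy
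solution satisfies
\begin{equation}\label{2.weight}
\sup_{t\ge0}\int_2^\infty e^{2(x-c_*t)}|U(t,x)|^2\,dx<\infty
\end{equation}
and
\begin{equation}\label{2.point}
|w(t,x)|\le C(1+t)^{3/8}e^{-(x-c_*t)/4},\ \ t\ge0,\ \ x\ge2.
\end{equation}
\end{theorem}
\begin{proof} Let $\Cal F(t):=\int\chi e^{2x}H(U)\,dx$. By Lemma
\ref{Lem.dec}, $U$ and its derivatives decay faster than any exponential
as $x\to\infty$, locally uniformly in $t$. Thus, $\Cal F$ is finite and
absolutely continuous, with $\Cal F'=\int\chi e^{2x}H'\Dx\mu\,dx$.
Integrating by parts by means of \eqref{2.der} and using \eqref{2.cal},
we obtain
\begin{equation}\label{2.F}
\Cal F'\le2c_*\Cal F-\int_1^2\chi'e^{2x}
\big(H'\mu+E(w+\sigma)p+\Pi\big)\,dx.
\end{equation}

We estimate the last term in terms of $R=R(t):=R_0+\ln(1+\Cal F(t))$,
where $R_0\ge2$ is chosen below. By \eqref{2.H},
$\|U\|^2_{L^2(R,\infty)}\le2e^{-2R}\Cal F\le2e^{-R}$. On any half-line,
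we have the interpolation inequalities
\begin{equation}\label{2.int}
\|w\|^2\le C\|U\|\,\|\Dx w\|,\ \ \
\|w\|_{L^\infty}\le C\|U\|^{1/4}\|\Dx w\|^{3/4}.
\end{equation}
Hence, $\int_0^\infty\min\{w^2,1\}\,dx\le R+C\|\Dx w\|$. By
\eqref{2.str}, the rescaled potential $W=\int_0^w(\varphi(z)-az)\,dz$
satisfies $W\ge w^2-C\min\{w^2,1\}$, and \eqref{1.energy} yields
\begin{equation}\label{2.en}
\|w(t)\|_{H^1}^2+\int_0^t\|\Dx\mu\|^2\,d\tau\le CR(t),
\end{equation}
with $C$ independent of $R_0$. It follows from \eqref{2.int} that
$|w|\le Ce^{-R/8}R^{3/8}\le1$ for $x\ge R$, if $R_0$ is large. The mean
of $\mu$ against a smooth bump of fixed shape in $[R,R+1]$ is then
bounded, so that $|\mu|\le C(1+R^{1/2}\|\Dx\mu\|)$ on $[1,2]$. Since
$U(t,0)$ is constant, \eqref{2.en} also gives $E\le e^{C\sqrt R}$ on
$[1,2]$. Thus,
$$
\Cal F'\le2c_*\Cal F+e^{C\sqrt R}(1+\|\Dx\mu\|^2).
$$
Let $M:=1+\max_{t\le T}e^{-2c_*t}\Cal F(t)$. Then,
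$R(t)\le C(1+t+\ln M)$ on $[0,T]$. Integrating the last inequality over
unit intervals and using \eqref{2.en}, we find
$$
M\le C+\sum_{n\ge0}e^{-2c_*n}e^{C\sqrt{1+n+\ln M}}
\le Ce^{C\sqrt{\ln M}}.
$$
Therefore, $M$ is bounded independently of $T$, which proves
\eqref{2.weight}. Finally, $R(t)\le C(1+t)$, and \eqref{2.point} follows
from \eqref{2.weight}, \eqref{2.int} and \eqref{2.en}.
\end{proof}

\section{The leading edge and the lower bound}\label{s3}

The arguments of this section only involve the region where the solution
is small. Let $\Omega$ be $\R^+$ or $\R$. We assume that
$w\in L^\infty_{\rm loc}([0,\infty);L^2(\Omega))$ is continuous and solves
\eqref{1.gen} in the set where $|w|<1$, that $w(0)$ has bounded support
and that $w\not\equiv0$. We also assume that, for some $K>0$,
\begin{equation}\label{3.hyp}
|w(t,x)|\le\eb\ \ \text{for}\ \ x\ge\gamma(t):=c_*t+K\ln(e+t),
\end{equation}
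where $\eb$ does not exceed a small constant $\eb_0$ which only depends
on the equation. Increasing $K$, we may assume that $w(0,x)=0$ for
$x\ge K$. We will show that $w$ does exceed $\eb$ not far behind the
curve $x=\gamma(t)$.

Let $v(t,x):=\chi(x-\gamma(t))w(t,x)$, extended by zero to $x\in\R$. By
Lemmas \ref{Lem.reg} and \ref{Lem.dec}, $v$ is smooth, decays faster
than any exponential in $x$ and satisfies $|\Dx^jv|\le C_j\eb$, with
$C_j$ independent of $w$ and $K$. Furthermore,
\begin{equation}\label{3.v}
\Dt v=\omega(\Dx)v+\Phi,\ \ \ \Phi=\Cal G[v]+\Phi_1,\ \ \ v(0)=0,
\end{equation}
where $\Phi_1$ is bounded and supported in $1\le x-\gamma(t)\le2$. We
call an exponent $\eta\ge1$ {\it admissible} if, for all $j\ge0$ and
$\delta>0$,
\begin{equation}\label{3.adm}
|\Dx^jv(t,x)|\le C_{j,\delta}\,e^{\delta t}e^{-\eta(x-c_*t)},\ \
t\ge0,\ \ x\in\R.
\end{equation}
By Lemma \ref{Lem.reg}, it suffices for this that
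$\|e^{\eta(x-c_*t)}v(t)\|\le C_\delta e^{\delta t}$ for all $\delta>0$.
(For $x\le\gamma(t)+3$, estimate \eqref{3.adm} is trivial.)

\begin{lemma}\label{Lem.one} The exponent $\eta=1$ is admissible.
\end{lemma}
\begin{proof} Let $y:=x-c_*t$, $z:=e^yv$ and $r:=(\Dx^2+k_1^2)z$. By
\eqref{1.symb} and \eqref{1.c},
$$
\frac12\frac d{dt}\|z\|^2=-\|r\|^2+(e^y\Cal G[v],z)+(e^y\Phi_1,z).
$$
Using \eqref{1.quad} and \eqref{A.hardy}, we have
\begin{multline*}
|(e^y\Cal G[v],z)|\le C\sum_{j\le2}\|e^{-y/3}\Dx^jz\|_{L^3}^3
\le C\|e^{-y/3}r\|_{L^3}^3\le\\
\le C\|e^{-y}r\|_{L^\infty}\|r\|^2\le C\eb\|r\|^2.
\end{multline*}
The term containing $\Phi_1$ is at most $C(e+t)^{2K}$. Thus, $\|z(t)\|$
grows at most polynomially if $\eb_0$ is small.
\end{proof}

\begin{lemma}\label{Lem.uc} The admissible exponents form a bounded set.
\end{lemma}
\begin{proof} Assume the contrary. We take $c:=c_*+1$ and the
corresponding number $\varrho$ and operator $\Cal Q$ of Lemma
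\ref{LemA.uc}. Let $L$ be large, in particular $ct+L\ge\gamma(t)+2$ for
all $t\ge0$, and set $y:=x-ct-L$. The function
$Z:=e^{-\varrho t}\chi(y)w$, extended by zero to $t<0$ and written in
the variables $(t,y)$, has the decay required in Lemma \ref{LemA.uc}.
For $y\ge2$, \eqref{1.quad} and \eqref{3.adm} give
$$
|\Cal QZ|=e^{-\varrho t}|\Cal G[w]|
\le Ce^{-y-L}\sum_{j\le2}|\partial_y^jZ|,
$$
with $C$ independent of $L$. For large $L$, the lemma shows that
$w(t,x)=0$ for $x>ct+L+2$.

We now take an interior point $(t_1,x_1)$ with $w(t_1,x_1)\ne0$. The
function $x-M(t-t_1)^2$ attains its maximum over $\supp w$ at some point
$(t_0,x_0)$. We have $x_0\ge x_1$ and, if $M$ is large, $t_0>0$. Since
$w(t_0,x)=0$ for $x\ge x_0$, the solution is small, and hence smooth,
near $(t_0,x_0)$. We introduce the new variable
$$
y:=x-x_0-M(t-t_1)^2+M(t_0-t_1)^2-(t-t_0)^2,
$$
so that $y\le-(t-t_0)^2$ on $\supp w$. For small $\delta>0$, the
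function $Z:=\chi(3+y/\delta)w$ is then smooth and supported in a small
neighborhood of $(t_0,x_0)$. It vanishes for $y>0$ and satisfies
$|\Cal QZ|\le C\sum_{j\le2}|\partial_y^jZ|$ for $-\delta\le y\le0$, with
$C$ independent of $\delta$. By Lemma \ref{LemA.uc}, $Z=0$ for
$y>-\delta$ if $\delta$ is small. This contradicts the fact that
$(t_0,x_0)\in\supp w$.
\end{proof}

The next proposition shows that the leading edge cannot be exponentially
small.

\begin{proposition}\label{Prop.edge} As $t\to\infty$, we have
$\|w(t)\|_{L^2(\gamma(t),\infty)}\ge e^{-o(t)}$.
\end{proposition}
\begin{proof} Let $\eta_0$ be admissible. The function $\Phi$ vanishes
for $x\le c_*t$ and, by \eqref{1.quad}, is bounded by
$C_\delta e^{\delta t}e^{-2\eta_0(x-c_*t)}$. Hence,
\begin{equation}\label{3.Phi}
\|e^{\eta x}\Phi(t)\|_{L^1\cap L^2}\le Ce^{(c_*\eta+\delta)t},\ \
0\le\eta<2\eta_0,\ \ \delta>0,
\end{equation}
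locally uniformly in $\eta$. Let
$\hat v(t,\nu):=\int e^{\nu x}v(t,x)\,dx$, where $\nu=\eta+ik$. Since
$\omega$ is even, \eqref{3.v} gives
\begin{equation}\label{3.duh}
\hat v(t,\nu)=\int_0^te^{\omega(\nu)(t-\tau)}\hat\Phi(\tau,\nu)\,d\tau.
\end{equation}
By \eqref{3.Phi}, the asymptotic amplitude
$$
\Cal A(\nu):=\int_0^\infty e^{-\omega(\nu)\tau}\hat\Phi(\tau,\nu)\,d\tau
$$
converges locally uniformly and is holomorphic in
$$
\Cal R(\eta_0):=\{\eta+ik:\ 1<\eta<2\eta_0,\ k>0,\
\Ree\omega(\eta+ik)>c_*\eta\}.
$$
This set is connected. Indeed, by \eqref{1.symb} and \eqref{1.c}, its
section at each $\eta\in(1,2\eta_0)$ is an interval containing $k_\eta$.

We claim that $\Cal A\not\equiv0$ in $\Cal R(1)$. Otherwise, for every
admissible $\eta_0$, the function $\Cal A$ vanishes in $\Cal R(\eta_0)$
and, $\Phi$ being real, in the conjugate set. We fix
$\eta:=\frac32\eta_0$ and $c>c_*$. For those $k$ for which
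$\Ree\omega(\nu)>c\eta$, we can then replace $\int_0^t$ by
$-\int_t^\infty$ in \eqref{3.duh}. For the other $k$, we keep
\eqref{3.duh}. In both cases, the modulus of the exponential factor is
at most $e^{c\eta(t-\tau)}$, and the Plancherel theorem gives
$$
\|e^{\eta x}v(t)\|\le\int_0^\infty e^{c\eta(t-\tau)}
\|e^{\eta x}\Phi(\tau)\|\,d\tau\le Ce^{c\eta t}.
$$
As $c>c_*$ is arbitrary, $\frac32\eta_0$ is admissible. Starting from
Lemma \ref{Lem.one} and iterating, we contradict Lemma \ref{Lem.uc}.
This proves the claim.

Let now $n(\eta,t):=\|e^{\eta(x-c_*t)}v(t)\|$ and $\eta\in(1,2)$. The
zeros of $\Cal A$ being isolated, the line $\Ree\nu=\eta$ contains a
compact segment of $\Cal R(1)$ on which $\Cal A\ne0$. On this segment,
$e^{-\omega t}\hat v\to\Cal A$ uniformly and $\Ree\omega>c_*\eta$. Hence,
$n(\eta,t)\ge1$ for large $t$. On the other hand, \eqref{3.duh} and
\eqref{3.Phi} give $n(\eta,t)\le C_\eta e^{(\Lambda(\eta)-c_*\eta)t}$,
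and $\Lambda(\eta)-c_*\eta\le C(\eta-1)^2$ by \eqref{1.c}. For small
$\delta>0$ and large $t$, the H\"older inequality thus yields
$$
1\le n(1+\delta,t)^{1+2\delta}
\le n(0,t)^\delta\,n(1+2\delta,t)^{1+\delta}
\le C_\delta\|v(t)\|^\delta e^{C\delta^2t}.
$$
Therefore, $\|v(t)\|\ge c_\delta e^{-C\delta t}$, with $C$ independent
of $\delta$, and the proposition is proved.
\end{proof}

It remains to pass from the size $e^{-o(t)}$ to the fixed size $\eb$.

\begin{theorem}\label{Th.low} Let the assumptions of this section hold
and let $0<c<c_*$. Then, for every sufficiently large $T$, there exist
$t\le T$ and $x\ge cT$ such that $|w(t,x)|>\eb$.
\end{theorem}
\begin{proof} Assume that $|w|\le\eb$ in $[0,T]\times[cT,\infty)$ for a
sequence $T\to\infty$. We now use the fixed cut-off $V:=\chi(x-cT)w$,
for which $|\Dx^jV|\le C_j\eb$ on $[1,T]\times\R$, and we set
$$
\Psi(\eta,t):=\ln\|e^{\eta x}V(t)\|.
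$$
We fix $\theta\in(c/c_*,1)$. Then, uniformly in $t\in[\theta T,T]$ and
$\eta\in[0,\frac34]$,
\begin{equation}\label{3.Psi}
\Psi(\eta,t)=c_*\eta t+o(T).
\end{equation}
Indeed, the lower bound follows from Proposition \ref{Prop.edge}. For
the upper bound, we use $|V|\le\eb$ for $x\le\gamma(t)+2$ and Lemma
\ref{Lem.one} for larger $x$.

Let $\eta\in[\frac14,\frac12]$, $t\in[\theta T,T]$ and $z:=e^{\eta x}V$.
By \eqref{1.symb},
$$
\Dt z=Sz+Bz+G,\ \ \ S:=\Lambda(\eta)-(\Dx^2+k_\eta^2)^2,
$$
where $B$ is skew-symmetric and commutes with $S$, and
$G=e^{\eta x}\Cal G[V]+G_1$. The term $G_1$ is due to the cut-off. By
\eqref{3.Psi} and the choice of $\theta$,
$$
\|G_1\|\le Ce^{\eta cT}\le T^{-1}\|z\|
$$
for large $T$. We introduce
$$
Q:=\frac{(Sz,z)}{\|z\|^2},\ \ \ r:=(S-Q)z,\ \ \
\Cal V:=\frac{\|r\|^2}{\|z\|^2}.
$$
Since $(r,z)=(r,Bz)=0$, we have
\begin{equation}\label{3.Q}
\Dt\Psi=Q+\frac{(G,z)}{\|z\|^2},\ \ \
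\Dt Q=2\Cal V+\frac{2(G,r)}{\|z\|^2}.
\end{equation}

Let $q:=c_*\eta$. By \eqref{1.c}, there is $d>0$ such that
$3d\le q\le\Lambda(\eta)-3d$ for all $\eta\in[\frac14,\frac12]$. The
symbol of $S$ equals $\omega(\eta)<0$ at $k=0$ and $\Lambda(\eta)$ at
$k=\pm k_\eta$. Hence, whenever $|Q-q|\le2d$, the symbol of $S-Q$ has
four real zeros which are uniformly bounded and separated, and Lemma
\ref{LemA.ode} applies. Together with \eqref{1.quad}, it gives
\begin{multline*}
\|e^{\eta x}\Cal G[V]\|\le C\sum_{j\le2}\|e^{-\eta x/2}\Dx^jz\|_{L^4}^2
\le C\|e^{-\eta x/2}r\|_{L^4}^2\le\\
\le C\|e^{-\eta x}r\|_{L^\infty}\|r\|\le C\eb\|r\|\le\frac12\|r\|
\end{multline*}
if $\eb_0$ is small. Inserting this in \eqref{3.Q}, we obtain
\begin{equation}\label{3.mon}
\Dt Q\ge\frac12\Cal V-2T^{-2}\ \ \text{whenever}\ \ |Q-q|\le2d.
\end{equation}

We next check that $Q$ stays in this range. For any value of $Q$, we
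have $\|z\|_{H^2}^2\le C(1+|Q|)\|z\|^2$ and
$\|e^{\eta x}\Cal G[V]\|\le C\eb\|z\|_{H^2}$, so that
$$
|\Dt\Psi-Q|\le C\eb(1+|Q|)+T^{-1}.
$$
For small $\eb_0$ and large $T$, the inequality $Q<q-d$ thus implies
$\Dt\Psi\le q-d/2$, and $Q>q+d$ implies $\Dt\Psi\ge q+d/2$. We divide
$[\theta T,T]$ into three equal intervals. By \eqref{3.Psi}, the first
one contains a time $t_0$ with $Q(t_0)\ge q-d$, and the last one
contains a time $t_1$ with $Q(t_1)\le q+d$. By \eqref{3.mon}, $Q$ cannot
cross $[q-2d,q-d]$ or $[q+d,q+2d]$ downwards if $T$ is large.
Consequently, $|Q-q|\le2d$ on $[t_0,t_1]$. Denoting by $\Cal T$ the
middle interval and integrating \eqref{3.mon}, we find
\begin{equation}\label{3.V}
\int_{\Cal T}\Cal V(\eta,t)\,dt\le8d+1,\ \ \ \tfrac14\le\eta\le\tfrac12.
\end{equation}

Finally, $\Psi$ is convex in $\eta$, with
$\partial_\eta^2\Psi=2\|(x-\partial_\eta\Psi)z\|^2/\|z\|^2$. The
uncertainty inequality \eqref{A.unc} therefore reads
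\begin{equation}\label{3.unc}
\Cal V\,\partial_\eta^2\Psi\ge c_1>0\ \ \text{on}\ \
[\tfrac14,\tfrac12]\times\Cal T,
\end{equation}
whereas the convexity and \eqref{3.Psi} give
$$
\int_{1/4}^{1/2}\partial_\eta^2\Psi\,d\eta
\le4\big(\Psi(\tfrac34,t)-\Psi(\tfrac12,t)\big)
-4\big(\Psi(\tfrac14,t)-\Psi(0,t)\big)=o(T).
$$
By \eqref{3.V}, \eqref{3.unc} and the Cauchy-Schwarz inequality on
$[\frac14,\frac12]\times\Cal T$,
$$
c_1\Big(\frac{(1-\theta)T}{12}\Big)^2
\le\iint\Cal V\,d\eta\,dt\ \iint\partial_\eta^2\Psi\,d\eta\,dt=o(T^2).
$$
This contradiction proves the theorem.
\end{proof}

\section{Long-time behavior: the speed of the front}\label{s4}

We return to the original variables and to the depth $X_\eb(t)$ defined
in \eqref{0.X}, which is finite and nondecreasing. Our first result
holds for every unstable composition.

\begin{theorem}\label{Th.univ} Let $f$ be as in Section \ref{s1} and let
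$\tilde f'(m)<0$. There exists $\eb_0=\eb_0(f,\lambda,m)>0$ such that
every energy solution $u\not\equiv m$ satisfies
$$
\limsup_{t\to\infty}\frac{X_\eb(t)}t\ge\clin,\ \ \ 0<\eb\le\eb_0.
$$
\end{theorem}
\begin{proof} Otherwise, the rescaled solution satisfies \eqref{3.hyp},
with $\eb/\beta$ in place of $\eb$, for some $K$. Theorem \ref{Th.low}
then gives $\liminf X_\eb(t)/t\ge\clin$, which is a contradiction.
\end{proof}

For nearly critical compositions, the two bounds match.

\begin{theorem}\label{Th.main} Let $f$ be as in Section \ref{s1}, odd
and such that \eqref{2.f} holds, and let $\lambda>f'(0)$. For instance,
$f$ may be the logarithmic nonlinearity \eqref{0.log} with $\lambda>2$,
or $f(u)=u^3$ with $\lambda>0$. There exists $m_0=m_0(f,\lambda)>0$ and,
for $|m|\le m_0$, there exists $\eb_0=\eb_0(f,\lambda,m)>0$ such that
every energy solution $u\not\equiv m$ satisfies
\begin{equation}\label{4.main}
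\clin t-o(t)\le X_\eb(t)\le\clin t+O(\ln t)\ \ \text{as }t\to\infty,
\ \ \ 0<\eb\le\eb_0.
\end{equation}
In particular, $X_\eb(t)/t$ converges to the speed \eqref{0.speed}.
\end{theorem}
\begin{proof} We choose $m_0$ and $\beta$ by Lemma \ref{Lem.pot}.
Estimate \eqref{2.point} gives the upper bound in \eqref{4.main}. It
also shows that \eqref{3.hyp} holds at every positive level, with a
suitable $K$. The lower bound then follows from Theorem \ref{Th.low}.
\end{proof}

\begin{corollary}\label{Cor.wall} Let $f$, $\lambda$ and $m$ be as in
Theorem \ref{Th.main} and let $g(m)\ne h$. Then, the variational
solution of \eqref{1.main} starting from the homogeneous mixture
$u_0\equiv m$ satisfies \eqref{4.main}.
\end{corollary}
Indeed, $u\equiv m$ is not a solution in this case, and Proposition
\ref{Prop.ex} applies. Thus, the speed of surface-directed spinodal
decomposition does not depend on the strength of the wall interaction,
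nor on whether a pure state is reached on the wall.

\begin{remark}\label{Rem.line} Theorems \ref{Th.univ} and \ref{Th.main}
also hold for the Cahn-Hilliard equation on the whole line, where
$u_0-m\in H^1(\R)$ has compact support and finite energy. In Definition
\ref{Def.sol}, one then requires $U-U_0\in L^\infty(0,T;H^2(\R))$ and
drops the condition at $x=0$. Only the proof of Theorem \ref{Th.up}
changes. No cut-off is needed, and \eqref{2.F} becomes
$\Cal F'\le2c_*\Cal F$. Applying this inequality to both $w(t,x)$ and
$w(t,-x)$, we obtain \eqref{2.en} with $R=C(1+t)$, and \eqref{2.point}
follows as before.
\end{remark}

We conclude with the Swift-Hohenberg equation
\begin{equation}\label{4.sh}
\Dt u=-(1+\Dx^2)^2u+\vartheta u-u^3,\ \ x\in\R,\ \ 0<\vartheta\le1.
\end{equation}

\begin{theorem}\label{Th.sh} There exists $\eb_0=\eb_0(\vartheta)>0$
such that, for every nonzero initial datum in $H^2(\R)$ with compact
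support and every $\eb\in(0,\eb_0]$, the solution of \eqref{4.sh}
satisfies (with $m=0$ in \eqref{0.X})
$$
\lim_{t\to\infty}\frac{X_\eb(t)}t=\frac4{3\sqrt3}
\big(2+\sqrt{1+6\vartheta}\big)\big(\sqrt{1+6\vartheta}-1\big)^{1/2}.
$$
\end{theorem}
\begin{proof} The right-hand side is the minimum of
$(8\eta^4+4\eta^2+\vartheta)/\eta$ over $\eta>0$. We rescale $x$, $t$
and $u$ so that this minimum is attained at $\eta=1$. The equation then
takes the form \eqref{1.gen}, with $\Cal G[w]=-w^3$ and
$0\le b<a^2/4$, and \eqref{1.c} holds. Multiplying it by $e^{\pm2x}w$,
which is justified by Lemma \ref{Lem.dec}, and using \eqref{1.symb}, we
have $\|e^{\pm x}w(t)\|\le Ce^{c_*t}$. Hence,
$\|w\|^2\le C+Ct^{1/2}\|w\|_{L^4}^2$. The decay of the energy gives
$\|\Dx^2w\|^2+\|w\|_{L^4}^4\le C(1+\|w\|^2)$, so that
$\|w(t)\|_{H^2}^2\le C(1+t)$. Consequently,
$$
|w(t,x)|^2\le2\|w(t)\|_{L^2(x,\infty)}\|\Dx w(t)\|
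\le C(1+t)^{1/2}e^{-(x-c_*t)}.
$$
This gives the upper bound and \eqref{3.hyp}, and Theorem \ref{Th.low}
gives the lower bound.
\end{proof}

\begin{remark}\label{Rem.open} Our results concern the speed, measured
by the depth reached up to time $t$. The physical theory \cite{vS} also
predicts a logarithmic delay of the front and the wavelength of the
pattern behind it. These predictions are not proved here. Furthermore,
the functional of Section \ref{s2} uses the primitive $U$ and is thus
limited to planar solutions. We do not know the largest range of
compositions for which \eqref{4.main} holds.
\end{remark}

\section{Appendix. Some auxiliary results}\label{sA}

The first lemma gives the two inequalities used in Section \ref{s3}.

\begin{lemma}\label{LemA.ode} Let $P$ be a monic polynomial of degree
$n$ with simple real zeros, let $z$ be a Schwartz function vanishing
near $-\infty$ and let $r:=P(-i\Dx)z$. Then, for $\delta\ge\frac18$,
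$1\le p\le\infty$ and $x_0\in\R$,
\begin{gather}
\sum_{j\le n}\|e^{-\delta x}\Dx^jz\|_{L^p}
\le C\|e^{-\delta x}r\|_{L^p},\label{A.hardy}\\
\|z\|^2\le C\|r\|\,\|(x-x_0)z\|.\label{A.unc}
\end{gather}
The constant $C$ only depends on $n$, on an upper bound for the moduli
of the zeros and on a lower bound for their mutual distances.
\end{lemma}
\begin{proof} The solutions of the homogeneous equation are combinations
of the bounded functions $e^{ik_lx}$, where $P(k_l)=0$. By the variation
of constants formula, $|\Dx^jz(x)|\le C\int_{-\infty}^x|r|\,dy$ for
$j<n$. The Young inequality gives \eqref{A.hardy} for these $j$, and the
equation gives it for $j=n$.

Let now $\hat z$ be the Fourier transform of $z$. Then,
$\|\hat z\|_{L^\infty}^2\le C\|z\|\,\|(x-x_0)z\|$ and
$|P(k)|\ge c\min_l|k-k_l|$. Separating the frequencies which are within
a distance $\ell$ of a zero, we have
$$
\|z\|^2\le C\ell\|z\|\,\|(x-x_0)z\|+C\ell^{-2}\|r\|^2,\ \ \ell>0.
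$$
Choosing $\ell$ so that the first term on the right equals
$\frac12\|z\|^2$, we obtain \eqref{A.unc}.
\end{proof}

The second lemma is a unique continuation result. It rests on a Carleman
estimate with linear weight whose constant does not depend on the
weight, an idea used for dispersive equations in \cite{KPV}.

\begin{lemma}\label{LemA.uc} For every $c\in\R$, there exists
$\varrho\ge1$ such that the operator
$\Cal Q:=\Dt+\varrho-c\,\partial_y-\omega(\partial_y)$ has the following
property. Let $Z\in C^\infty(\R^2)$ vanish for $y\le y_0$ and satisfy
$$
|\Dt Z|+\sum_{j\le4}|\partial_y^jZ|\le C_\eta e^{-|t|-\eta y}\ \
\text{for every }\eta>0.
$$
Assume that $|\Cal QZ|\le\rho(y)\sum_{j\le2}|\partial_y^jZ|$ for
$y\ge y_1$, where $\int_{y_1}^\infty\rho\,dy\le\frac1{24}$. Then, $Z=0$
for $y>y_1$.
\end{lemma}
\begin{proof} Let $\tilde Z$ and $Y$ be the Fourier transforms in $t$ of
$Z$ and $\Cal QZ$. For each frequency $\tau$, we have
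$\Theta(\partial_y)\tilde Z=Y$, where
$$
\Theta(\nu):=\nu^4+a\nu^2-c\nu+b+\varrho+i\tau.
$$
If $\varrho$ is large, all the zeros $\nu_l$ of $\Theta$ are large,
uniformly in $\tau$, so that $|\Theta'(\nu_l)|\ge|\nu_l|^3\ge1$. Let
$\Theta_l(\nu):=\Theta(\nu)/(\nu-\nu_l)$ and
$Z_l:=\Theta_l(\partial_y)\tilde Z$. Then,
$\partial_yZ_l-\nu_lZ_l=Y$ and, by the Lagrange interpolation formula,
$$
\partial_y^j\tilde Z=\sum_{l=1}^4\frac{\nu_l^j}{\Theta'(\nu_l)}Z_l,\ \
j\le2.
$$
Each $Z_l$ vanishes for $y\le y_0$ and decays faster than any
exponential as $y\to+\infty$. Given $\eta>0$, we integrate its equation
from $-\infty$ if $\Ree\nu_l\le-\eta$ and from $+\infty$ otherwise. In
both cases,
$$
e^{\eta y}|Z_l(\tau,y)|\le\int_\R e^{\eta y'}|Y(\tau,y')|\,dy'.
$$
By the Minkowski inequality and the Plancherel theorem,
$$
M_\eta:=\sup_ye^{\eta y}\sum_{j\le2}\|\partial_y^jZ(\cdot,y)\|
\le12\int_\R e^{\eta y}\|\Cal QZ(\cdot,y)\|\,dy
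\le Ce^{\eta y_1}+\frac12M_\eta,
$$
with $C$ independent of $\eta$. As $M_\eta$ is finite,
$\|Z(\cdot,y)\|\le2Ce^{-\eta(y-y_1)}$, and it remains to let
$\eta\to\infty$.
\end{proof}

\end{document}
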